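\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bH}{\mathbf H}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Zc}{\mathcal Z^{\mathrm{cyc}}}
\newcommand{\Za}{\mathcal Z^{\mathfrak a}}
\newcommand{\za}{\zeta^{\mathfrak a}}
\newcommand{\zc}{\zeta_{\mathrm{cyc}}}
\DeclareMathOperator{\ev}{ev}

\title[Shifted factorials and cyclotomic zeta values]
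{Noncommutative shifted factorials and the\\
cyclotomic Kaneko--Zagier correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bachmann, Takeyama and Tasaka conjectured that every linear congruence
modulo $p$ among multiple harmonic $q$-sums at $p$-th roots of unity,
valid for all large primes, yields a relation modulo $\pi^2$ among the real
symmetric multiple zeta values. We prove this, and show that these
congruences are exactly the relations satisfied by a $q$-deformation of
the motivic symmetric values. The proof is written in terms of the noncommutative
shifted factorials of M.~Schlosser [arXiv:math/0411136].
\end{abstract}

\maketitle

\section{Introduction}

Finite multiple zeta values are multiple harmonic sums, truncated at a
prime $p$ and reduced modulo $p$. Symmetric multiple zeta values are
real numbers, considered modulo $\pi^2$. Kaneko and Zagier conjectured that
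the two families obey the same relations. See \cite{K} for a survey and
\cite{BR,Se,Ts} for recent work on variants of the conjecture.
Thanks to Akagi, Hirose and Yasuda, Chatzistamatiou, and Jarossay, the
relations among \emph{motivic} symmetric values are known to hold on the
finite side (see \cite{Ch,J1,R}). The opposite passage, from congruences to
identities between real numbers, has remained out of reach.

Bachmann, Takeyama and Tasaka \cite{BTT} found a common source for the two
families in the multiple harmonic $q$-sums at a primitive $p$-th root of
unity $\xi_p$. Reduction modulo $1-\xi_p$ gives the finite values, while the
choice $\xi_p=e^{2\pi i/p}$ and the limit $p\to\infty$ give the symmetric
ones. Exact identities in $\Q(\xi_p)$ can thus be sent to both sides, a
method developed further by Takeyama and Tasaka \cite{TT}. The
\emph{cyclotomic analogues} of finite multiple zeta values are, however,
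defined in \cite{BTT} by reducing the $q$-sums modulo $p$, and a congruence
cannot be passed to an archimedean limit. It is conjectured in
\cite[Sec.~3]{BTT} that the algebra $\Zc$ of these analogues nevertheless
maps homomorphically to the symmetric values. To our knowledge this
conjecture has been open.

We prove it here, in a stronger form. To each $q$-sum we attach a power
series in $q-1$ whose coefficients are motivic multiple zeta values modulo
$\zeta(2)$, the constant term being the symmetric value. We show that the
cyclotomic analogues and these series satisfy \emph{precisely the same}
relations. Thus the motivic form of the Kaneko--Zagier correspondence is
true after $q$-deformation. It follows that $\Zc$ is an integral domain of
infinite transcendence degree, whose dimensions grow exponentially with the
weight.

Our notation for ordered products comes from Schlosser's paper \cite{S}, which builds on work of
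Tirao \cite{T}. Its key idea is to interlace numerator and denominator
factors, so that an ordered product of quotients $(C+mI)^{-1}(A+mI)$ can be
split, shifted and telescoped like one hypergeometric term, even though $A$
and $C$ do not commute. For free parameters, these products and their basic
analogues are the generating series of all multiple harmonic sums and
$q$-sums. We cut them into blocks of equal length and study the result as a
function of the number of blocks.

Several other ideas are borrowed. Extracting a power series from
congruences at roots of unity goes back to Ohtsuki \cite{O}. Comparing
expansions at different roots of unity $\ell$-adically is due to Habiro
\cite{H}, and a Frobenius twist appears in such comparisons in \cite{GSWZ}.
Theorem~\ref{mult} is a variant of Jarossay's description of Frobenius by
harmonic sums \cite{J1}, and Lemma~\ref{dense} is close to results of
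Chatzistamatiou and \"Unver \cite{CU}. We prove both in the form we need.

Section~\ref{secprel} fixes the notation and states the results we quote.
Section~\ref{secel} contains three elementary lemmas, which allow us to
evaluate an ordered product ``at length zero''. In Section~\ref{secmult} we
obtain a multiplication formula for shifted factorials, and in
Section~\ref{secroot} we use it to connect the expansions of $q$-shifted
factorials at different roots of unity. The main results are
Theorem~\ref{main} and Corollary~\ref{btt} in Section~\ref{secmain}.
Section~\ref{secmore} draws further consequences.

We do not prove the original Kaneko--Zagier conjecture. In \cite{BTT} it is
also conjectured that the maps from $\Zc$ to the finite and to the symmetric
values have the same kernel. Now that the second map is known to exist, this
statement is equivalent to the original conjecture, and it remains open.

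\section{Preliminaries}\label{secprel}

\subsection{Multiple harmonic sums and $q$-sums}

An \emph{index} is a tuple $\bk=(k_1,\dots,k_r)$ of positive integers, of
weight $k_1+\dots+k_r$ and depth $r\ge0$. Let $\h$ be the $\Q$-vector space
with the indices as a basis. With $[m]=(1-q^m)/(1-q)$, put
\begin{equation*}
z_N(\bk;q)=\sum_{N>m_1>\dots>m_r>0}\ \prod_{i=1}^r
\frac{q^{(k_i-1)m_i}}{[m_i]^{k_i}},\qquad H_N(\bk)=z_N(\bk;1).
\end{equation*}
Both equal $1$ for $\bk=\varnothing$. We extend $H_N$ linearly to $\h$, and
$z_N$ to $\h[q]=\Q[q]\otimes\h$. The sums $z_N$ multiply according to a
product $*_q$ on $\h[q]$, independent of $N$, which at $q=1$ becomes the
harmonic product $*$.

The finite multiple zeta values and their cyclotomic analogues are
\begin{align*}
\zeta_\cA(\bk)&=(H_p(\bk))_p\in
\cA=\prod_p\Z/(p)\Big/\bigoplus_p\Z/(p),\\
\zc(\bk)&=(z_p(\bk;\xi_p))_p\in
\prod_p\Z[\xi_p]/(p)\Big/\bigoplus_p\Z[\xi_p]/(p).
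\end{align*}
Let $\Zc_k$ be the $\Q$-span of the $\zc(\bk)$ of weight $k$, and let
$\Zc=\sum_k\Zc_k$. We extend $\zc$ to $\h[q]$ by sending $q$ to
$\boldsymbol\xi=(\xi_p)_p$. From $z_p(1;\xi_p)=(1-\xi_p)(p-1)/2$ and
$(1)*_q\bk=(1)*\bk+r(1-q)\bk$ one gets, as in \cite{BTT},
\begin{equation}\label{shift}
(1-\boldsymbol\xi)\,\zc(\bk)=-\frac2{2r+1}\,\zc((1)*\bk).
\end{equation}
Hence $\Zc=\zc(\h[q])$, and this is an algebra.

Let $\cZ\subset\mathbb R$ be the $\Q$-algebra of multiple zeta values. In
terms of shuffle regularized values, the symmetric values are
\begin{equation*}
\zeta_\cS(\bk)=\sum_{i=0}^r(-1)^{k_1+\dots+k_i}
\zeta(k_i,\dots,k_1)\,\zeta(k_{i+1},\dots,k_r)\in\cZ/\zeta(2)\cZ.
\end{equation*}

\subsection{Noncommutative shifted factorials}

The shifted factorials of type I from \cite{S} are
\begin{align*}
\left\lceil\begin{matrix}A\\C\end{matrix}\right\rfloor_k
&=\prod_{j=1}^k(C+(k-j)I)^{-1}(A+(k-j)I),\\
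\left\lceil\begin{matrix}A\\C\end{matrix};q,Z\right\rfloor_k
&=\prod_{j=1}^k(I-Cq^{k-j})^{-1}(I-Aq^{k-j})Z,
\end{align*}
where $j$ increases from left to right. Let $\cR$ be the ring of formal
series in two noncommuting variables $X,Y$, with identity $I$ and with
scalars as required. We write $Y_\bk=X^{k_1-1}Y\cdots X^{k_r-1}Y$, and
$\langle F,W\rangle$ for the coefficient of a word $W$ in $F\in\cR$.
Since
\begin{equation*}
(mI-X)^{-1}(mI-X+Y)=I+\sum_{k\ge1}m^{-k}X^{k-1}Y,
\end{equation*}
we have
\begin{equation}\label{genH}
\bH_N:=\sum_\bk H_N(\bk)\,Y_\bk=
\left\lceil\begin{matrix}I-X+Y\\I-X\end{matrix}\right\rfloor_{N-1}.
\end{equation}
Likewise, with $A=I+(1-q)Y$ and $C=q(I+(1-q)X)$,
\begin{equation}\label{genZ}
\bZ_N:=\sum_\bk z_N(\bk;q)\,Y_\bk=
\left\lceil\begin{matrix}CA^{-1}\\C\end{matrix};q,A\right\rfloor_{N-1}
=R(q^{N-1})\cdots R(q),
\end{equation}
where
\begin{equation*}
R(x)=I+\sum_{k\ge1}\frac{(1-q)^kx^{k-1}}{(1-x)^k}\,X^{k-1}Y.
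\end{equation*}
These two products are the right-hand sides of the type I Chu--Vandermonde
summations in \cite[Sec.~4]{S}.

\subsection{Motivic multiple zeta values}\label{secmot}

We quote three groups of results.

\smallskip
\noindent (M1) \emph{The Galois group} \cite{DG,B}. The de Rham Galois group
of mixed Tate motives over $\Z$ is $G=U\rtimes\mathbb G_m$, where $U$ is
prounipotent and its graded Lie algebra is free on one generator in each odd
weight $k\ge3$. Write $\tau\colon\mathbb G_m\to G$ for the splitting. The
group $G$ acts on $\cR$ by continuous automorphisms: $g=u\,\tau(c)$ acts by
\begin{equation}\label{act}
g(X)=cX,\qquad g(Y)=c\,\Phi_u^{-1}Y\Phi_u,
\end{equation}
with a group-like series $\Phi_u$. The functions
$\za(\bk)\colon u\mapsto\langle\Phi_u,Y_\bk\rangle$ are the motivic multiple
zeta values modulo $\zeta(2)$. They span the coordinate ring $\Za$ of $U$, and
$\za(\bk)\mapsto\zeta(\bk)$ defines a homomorphism $\Za\to\cZ/\zeta(2)\cZ$.
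The functions $\za(3),\za(5),\dots$ are additive characters and form
coordinates on the abelianization $U^{\mathrm{ab}}$.

\smallskip
\noindent (M2) \emph{Symmetric values} \cite{Ch,J1,J2,R}. Define
$\za_\cS\colon\h\to\Za$ by
\begin{equation*}
\za_\cS(\bk)(u)=\langle\Phi_u^{-1}Y\Phi_u,\,YY_\bk\rangle.
\end{equation*}
This map is multiplicative for $*$, and $\za_\cS(\bk)$ maps to
$\zeta_\cS(\bk)$ in $\cZ/\zeta(2)\cZ$. There is a $\Q$-algebra homomorphism
$\Za\to\cA$ which sends $\za_\cS(\bk)$ to $\zeta_\cA(\bk)$.

\smallskip
\noindent (M3) \emph{Frobenius} \cite{F,U,Y}. For each odd prime $\ell$ there
are an element $\phi_\ell=u_\ell\,\tau(1/\ell)\in G(\Q_\ell)$ and an
$\cR$-valued function $\Lambda(z)$ with $\Lambda(0)=I$, whose coefficients
are rigid analytic on $\{|z-1|\ge1\}\cup\{\infty\}$, such that
\begin{equation}\label{frob}
z\frac{d\Lambda}{dz}=\Big(X+\frac z{1-z}Y\Big)\Lambda
-\Lambda\Big(X+\frac{z^\ell}{1-z^\ell}\,\ell\phi_\ell(Y)\Big).
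\end{equation}
For odd $k\ge3$, the number $\za(k)(u_\ell)$ is, up to sign, the
Kubota--Leopoldt value $L_\ell(k,\omega^{1-k})$ \cite{Co,F}.

\smallskip
The subspace $X\cR+\cR X$ is stable under \eqref{act}, and the words outside
it are $I$ and the $YY_\bk$. Therefore
\begin{equation}\label{star}
g^*\bk=c^{-1}\sum_\bl\langle g(YY_\bl),YY_\bk\rangle\,\bl
\end{equation}
defines a right action of $G$ on $\h$, which does not increase the weight.
For $u\in U$ and $v\in\h$, the coefficient of $\varnothing$ in $u^*v$ is
$\za_\cS(v)(u)$. Consequently
\begin{equation}\label{equiv}
\za_\cS(u^*v)(u')=\za_\cS(v)(uu')\qquad(u,u'\in U).
\end{equation}

\section{Elementary lemmas on ordered products}\label{secel}

Let $\cB$ be a commutative $\Q$-algebra, and let $\cO$ be a commutative
$\cB[M]$-algebra whose elements can be evaluated in $\cB$ at integers $M$. We
call $\cO$ \emph{summable} if for every $f\in\cO$ we have $f-f(0)\in M\cO$
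and $f(M)=g(M+1)-g(M)$ for some $g\in\cO$. For a field $K\supset\Q$, the
rings $K[M]$ and $K[M]((t))$ are summable.

Here is an $\ell$-adic example. For a Banach algebra $\cB$ over $\C_\ell$,
let $\cB_\rho$ be the Banach algebra of series $\sum b_jM^j$ with
$\|b_j\|\rho^j\to0$, normed by $\max_j\|b_j\|\rho^j$. Put
$\cB\{M\}=\bigcup_{\rho>1}\cB_\rho$. The antidifference $B_{j+1}(M)/(j+1)$ of
$M^j$, where $B_{j+1}$ is the Bernoulli polynomial, has coefficients of
absolute value at most $\ell(j+1)$. So each element of $\cB_\rho$ has an
antidifference in $\cB_{\rho'}$ for $1<\rho'<\rho$. Thus $\cB\{M\}$ is
summable, and so is $\cB\{M\}[1/\delta]$, over $\cB[1/\delta]$, for
$\delta\in\cB$.

We denote by $\cS(\cO)$ the set of sequences which are finite sums
\begin{equation}\label{rep}
\sigma(M)=\sum_\bl f_\bl(M)H_M(\bl)\qquad(M\ge1),\qquad f_\bl\in\cO.
\end{equation}

\begin{Lemma}\label{clos}
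Let $\cO$ be summable. If $f\in\cO[1/M]$, then
$\sum_{0<m<M}f(m)H_m(\bl)$ lies in $\cS(\cO)$. Further, if $P(M)$ is a series
in $X,Y$ with constant term $I$ and coefficients in $\cO[1/M]$, then all
coefficients of $\Pi_M=P(M-1)\cdots P(1)$ lie in $\cS(\cO)$.
\end{Lemma}

\begin{proof}
We use induction on the depth of $\bl$. For $f=M^{-k}$ with $k\ge1$ the sum
is $H_M(k,\bl)$, so we may assume that $f\in\cO$. Let $g$ be an
antidifference of $f$. If $\bl=\varnothing$, the sum is $g(M)-g(1)$. If
$\bl=(l,\bl')$, summation by parts gives
\begin{equation}\label{abel}
\sum_{0<m<M}f(m)H_m(\bl)=g(M)H_M(\bl)-
\sum_{0<m<M}\frac{g(m)+f(m)}{m^l}\,H_m(\bl'),
\end{equation}
and the inductive hypothesis applies. The second assertion follows from the
first by induction on the length of a word, using the telescoping identity
$\Pi_M=I+\sum_{0<m<M}(P(m)-I)\,\Pi_m$.
\end{proof}

\begin{Lemma}\label{indep}
For $\cO=\C_\ell\{M\}$, the functions $f_\bl$ in \eqref{rep} are determined
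by the sequence $\sigma$.
\end{Lemma}

\begin{proof}
We use a standard argument from difference algebra. A nonzero element of the
fraction field of $\cO$ has only finitely many zeros and poles in $\Z$. In
particular, an element of period $1$ is constant.

Order the indices by weight, breaking ties arbitrarily. Suppose that
$\sum f_\bl(M)H_M(\bl)=0$ for all large $M$, with $f_\bl$ in the fraction
field and not all zero. Choose the relation so that its largest index is as
small as possible, and normalize the coefficient of that index to $1$.
Subtract the relation at $M$ from the relation at $M+1$. In the resulting
relation $H_M(\bl)$ has the coefficient
\begin{equation}\label{diff}
f_\bl(M+1)-f_\bl(M)+\sum_{l\ge1}M^{-l}f_{(l,\bl)}(M+1).
\end{equation}
The largest index has dropped out, so all these coefficients vanish. Hence
the $f_\bl$ of maximal depth are constant. This depth is positive, since
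$H_M(\varnothing)=1$. Let $(l,\bl)$ be of maximal depth with
$f_{(l,\bl)}\neq0$. By \eqref{diff}, $f_\bl(M+1)-f_\bl(M)$ has a pole at $0$
and at no other integer. So $f_\bl$ has poles either at all of $1,2,3,\dots$
or at all of $0,-1,-2,\dots$, which is impossible.
\end{proof}

We can therefore define the \emph{value at zero} of a sequence \eqref{rep} in
$\cS(\C_\ell\{M\})$ by
\begin{equation*}
\ev\sigma=\sum_\bl f_\bl(0)\,\bl\ \in\ \C_\ell\otimes\h.
\end{equation*}
If the $f_\bl$ are polynomials over a number field $K$, then $\ev\sigma$ lies
in $K\otimes\h$ and does not depend on $\ell$ or on the embedding of $K$.

\begin{Lemma}\label{integ}
Let $w\in\h[q]$ and $z_M(w;q)=\sum_{j\ge0}\sigma_j(M)(q-1)^j$. Then
$\sigma_j\in\cS(\Q[M])$. If $w$ is $p$-integral and $j\le p-2$, then
$\ev\sigma_j$ is $p$-integral and
\begin{equation*}
\sigma_j(p)\equiv H_p(\ev\sigma_j)\pmod p.
\end{equation*}
\end{Lemma}

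\begin{proof}
We may assume that $w=\bk$. With $t=q-1$ we have
\begin{equation*}
q^m=\sum_{i\ge0}\binom mit^i,\qquad
[m]=m\sum_{i\ge0}\binom{m-1}i\frac{t^i}{i+1}.
\end{equation*}
So the coefficient of $t^i$ in $q^{(k-1)m}/[m]^k$ is a Laurent polynomial in
$m$ of degree at most $i-1$, and it is $p$-integral if $i\le p-2$. The first
assertion now follows from Lemma~\ref{clos}.

For $0\le d<p$, let $\cS_d$ consist of the sequences \eqref{rep} with all
$f_\bl\in\Z_{(p)}[M]$ of degree at most $d$. A polynomial over $\Z_{(p)}$ of
degree less than $d$ has an antidifference over $\Z_{(p)}$ of degree at most
$d$, as one sees in the basis $\binom Mi$. The recursion \eqref{abel} then
shows that $\sum_{0<m<M}f(m)H_m(\bl)\in\cS_d$ whenever
$f\in\Z_{(p)}[M,1/M]$ has degree less than $d$. By induction on the depth of
$\bk$ we obtain $\sigma_j\in\cS_j$ for $j\le p-2$. Finally, $H_p(\bl)$ is
$p$-integral and $f_\bl(p)\equiv f_\bl(0)\pmod p$.
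\end{proof}

\section{A multiplication formula}\label{secmult}

Let $\ell$ be an odd prime. For commuting $x$ and $y$, the factors in
\eqref{genH} can be sorted by divisibility by $\ell$:
\begin{equation}\label{gauss}
\bH_{\ell M}(x,y)=\bH_M\Big(\frac x\ell,\frac y\ell\Big)
\prod_{0<m<\ell M,\ \ell\nmid m}\frac{m-x+y}{m-x}.
\end{equation}
The last product is a quotient of Morita gamma functions. It is analytic in
$M$ and equals $1$ at $M=0$. Interlaced factors cannot be sorted in this way.
Nevertheless, the value of \eqref{gauss} at zero has a noncommutative
extension, in which the scaling by $1/\ell$ is replaced by $\phi_\ell$.

\begin{Theorem}\label{mult}
Let $\sigma\in\cS(\C_\ell\{M\})$. Then the sequence $\sigma(\ell M)$ also
lies in $\cS(\C_\ell\{M\})$, and its value at zero is $\phi_\ell^*\ev\sigma$.
\end{Theorem}

For the proof we need an estimate for the series
$\Lambda(z)=\sum_{N\ge0}\lambda_Nz^N$ of (M3).

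\begin{Lemma}\label{lam}
There is a series $\lambda(M)$ in $X,Y$, with coefficients in
$\C_\ell\{M\}$, such that $\lambda_{\ell M}=\lambda(M)$ for all $M\ge1$.
\end{Lemma}

\begin{proof}
Put $y=z/(1-z)$ and $\gamma=\ell^{1/(\ell-1)}$. The coefficients of $\Lambda$
are analytic on $|y|\le1$, and \eqref{frob} reads
\begin{equation*}
y(1+y)\frac{d\Lambda}{dy}=X\Lambda-\Lambda X+yY\Lambda
-\frac{y^\ell}{(1+y)^\ell-y^\ell}\,\Lambda\,\ell\phi_\ell(Y).
\end{equation*}
The roots of the denominator have absolute value $\gamma$. The right-hand
side vanishes at $y=0$ and $y=-1$, because the left-hand side does. By
induction on the length of a word, each coefficient of $\Lambda$ is therefore
analytic on $|y|<\gamma$.

Write $\Lambda=I+\sum_{i\ge0}c_iy^{i+1}$. For $M\ge1$ we get
\begin{equation*}
\lambda_{\ell M}=\sum_{i\ge0}c_i\binom{\ell M-1}i
=\sum_{i\ge0}c_i\prod_{j=1}^i\Big(\frac{\ell M}j-1\Big).
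\end{equation*}
Let $1<\rho<\ell$. In $(\C_\ell)_\rho$ the factors with $\ell\nmid j$ have
norm $1$. Since $|n!|\ge\gamma^{-n}$, the product has norm at most
$(\rho\gamma)^{i/\ell}$. As $(\rho\gamma)^{1/\ell}<\gamma$, the series
converges coefficientwise in $(\C_\ell)_\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mult}]
It suffices to treat $\sigma(M)=H_M(\bk)$. In the notation of \cite{S},
consider the noncommutative hypergeometric series
\begin{equation*}
F(z)=(1-z)\,{}_2F_1\!\left\lceil\begin{matrix}I-X+Y,\,I\\I-X\end{matrix}
;zI\right\rfloor=(1-z)\sum_{N\ge0}\bH_{N+1}z^N.
\end{equation*}
Write $F(z)=\sum a_Nz^N$. Then $a_0=I$, and removing the first factor of
$\bH_{N+1}$ gives
\begin{equation}\label{an}
a_N=(NI-X)^{-1}Y\bH_N,\qquad\bH_N=a_0+\dots+a_{N-1}\qquad(N\ge1).
\end{equation}
Modulo the left ideal $\cR X$, this says that $F$ is the unique power series
solution of
\begin{equation*}
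z\frac{dF}{dz}\equiv\Big(X+\frac z{1-z}Y\Big)F,\qquad F(0)\equiv I.
\end{equation*}
By \eqref{frob}, the series $\Lambda(z)\,\phi_\ell(F)(z^\ell)$ solves the same
problem. Comparing coefficients of $z^{\ell M}$, we find
\begin{equation}\label{conv}
a_{\ell M}\equiv\phi_\ell(a_M)+T(M)\pmod{\cR X},
\end{equation}
where $T(M)=\sum_{m=0}^{M-1}\lambda(M-m)\,\phi_\ell(a_m)$.

The coefficients of $T(M)$ lie in $\cS(\C_\ell\{M\})$. To see this, let $\cB$
be the algebra $(\C_\ell)_\rho$ in a new variable $M'$, with $1<\rho<\ell$.
The coefficients of $\lambda(M'-m)$ lie in $\cB\{m\}$. For $m\ge1$, those of
$\phi_\ell(a_m)$ are linear combinations of terms $m^{-k}H_m(\bl)$. So we can
apply Lemma~\ref{clos} over $\cB$, and afterwards put $M'=M$.

Now insert \eqref{an} into \eqref{conv}, reduce modulo $X\cR$ as well, and
multiply by $\ell M$. The result is
\begin{equation*}
Y\bH_{\ell M}\equiv\ell\,\phi_\ell(Y\bH_M)+\ell M\,T(M)\pmod{X\cR+\cR X}.
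\end{equation*}
By \eqref{star}, the coefficient of $YY_\bk$ in this congruence gives
\begin{equation*}
H_{\ell M}(\bk)=H_M(\phi_\ell^*\bk)+\ell M\,\langle T(M),YY_\bk\rangle.
\end{equation*}
Owing to its factor $M$, the last term is annihilated by $\ev$.
\end{proof}

\section{Expansions at roots of unity}\label{secroot}

The classical $q$-shifted factorial can be cut into blocks of length $n$,
\begin{equation*}
(a;q)_{nM}=\prod_{m=0}^{M-1}(aq^{nm};q)_n.
\end{equation*}
No factors are exchanged here, so the identity extends to \eqref{genZ}:
\begin{equation}\label{block}
\begin{split}
\bZ_{nM}&=P_n(M-1)\cdots P_n(1)\,\bZ_n,\\
P_n(M)&=R(q^{nM+n-1})\cdots R(q^{nM+1})R(q^{nM}).
\end{split}
\end{equation}

Fix $w\in\h[q]$. Let $\xi$ be a root of unity of order $n$, and put
$q=\xi(1+t)$ and $\cO=\Q(\xi)[M]((t))$. For $0<i<n$ the element $1-q^{nM+i}$
is a unit of $\cO$, while $1-q^{nM}$ is $M$ times a unit. By \eqref{block}
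and Lemma~\ref{clos}, we have $z_{nM}(w;q)\in\cS(\cO)$. Applying $\ev$ to
each coefficient of $t$, we obtain an element
\begin{equation*}
E_\xi(w)\in\Q(\xi)((t))\otimes\h.
\end{equation*}
For example, $E_1(w)=\sum_j(\ev\sigma_j)\,t^j$ in the notation of
Lemma~\ref{integ}, with constant term $w|_{q=1}$.

Let $V_\xi\subset\Q(\xi)\otimes\h$ be the span of the coefficients of
$E_\xi(w)$. It is finite-dimensional. Since $z_N(w;q)\in\Q(q)$, Galois
conjugation permutes the spaces $V_\xi$ with $\xi$ of order $n$. Their sum is
therefore $\Q(\xi)\otimes V_n$ for a \emph{rational} subspace $V_n\subset\h$.

\begin{Theorem}\label{glue}
For every $n\ge1$ and every odd prime $\ell$,
\begin{equation*}
\phi_\ell^*(\Q_\ell\otimes V_n)=\Q_\ell\otimes V_{n\ell}.
\end{equation*}
\end{Theorem}

\begin{proof}
We extend scalars to $\C_\ell$. Write $n=n_0\ell^a$ with $\ell\nmid n_0$. Let
$\xi$ and $\xi'$ be roots of unity of orders $n$ and $n\ell$ with the same
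prime-to-$\ell$ component $\xi_0$. Every root of either order belongs to such
a pair, so it is enough to prove that $\phi_\ell^*V_\xi=V_{\xi'}$.

Put $x=q/\xi_0$ and $r=\ell^{-1/(\ell^a(\ell-1))}$. Let $\cB$ be the Banach
algebra of power series convergent on the closed disc $|x-1|\le r$, with its
multiplicative supremum norm. The disc contains all $\ell^{a+1}$-th roots of
unity, and in particular the points $q=\xi$ and $q=\xi'$. For
$0\le b\le a+1$, the function $\delta_b=x^{\ell^b}-1$ is a product of
$\ell^b$ linear factors of norm $r$. With $\delta=\delta_{a+1}$ we thus have
\begin{equation}\label{norms}
\|\delta\|=\ell^{-\ell/(\ell-1)},\qquad
\delta/\delta_b\in\cB,\qquad\|\delta/\delta_b\|\le1/\ell\qquad(b\le a).
\end{equation}

Fix $1<\rho<\ell$. We have $q^{n\ell M}=(1+\delta)^{n_0M}=1+M\delta\,e(M)$,
where
\begin{equation*}
e(M)=n_0\sum_{j\ge0}\frac{(n_0M-1)\cdots(n_0M-j)}{(j+1)!}\,\delta^j.
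\end{equation*}
Since $|(j+1)!|\ge\ell^{-j/(\ell-1)}$, the $j$-th term has norm at most
$(\rho/\ell)^j$ in $\cB_\rho$. So $e$ is a unit of $\cB_\rho$ of norm $1$.
The denominators occurring in $P_{n\ell}(M)$ are powers of
\begin{equation*}
D_i=q^{n\ell M+i}-1=(q^i-1)+q^iM\delta\,e(M),\qquad0\le i<n\ell.
\end{equation*}
There are three cases.
\begin{itemize}
\item For $i=0$, the element $D_i$ is $M\delta$ times a unit.
\item If $n_0\nmid i$, then $|\xi_0^i-1|=1$ and $\|D_i-(\xi_0^i-1)\|<1$, so
$D_i$ is a unit.
\item If $n_0\mid i$ and $i>0$, write $i=\ell^bi'$ with $\ell\nmid i'$. Then
$b\le a$ and $q^i=(1+\delta_b)^{i'}$. By \eqref{norms},
$\|D_i/\delta_b-i'\|<1$, so $D_i$ is $\delta_b$ times a unit.
\end{itemize}
Hence $P_{n\ell}(M)$ has coefficients in $\cB\{M\}[1/\delta,1/M]$. Putting
$M=0$ in the last two cases shows that $\bZ_{n\ell}$ has coefficients in
$\cB[1/\delta]$. Now \eqref{block} and Lemma~\ref{clos} give a finite
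expansion
\begin{equation}\label{disc}
z_{n\ell M}(w;q)=\sum_\bl f_\bl(M,q)\,H_M(\bl),\qquad
f_\bl\in\cB\{M\}[1/\delta].
\end{equation}

Consider $E=\sum_\bl f_\bl(0,q)\,\bl$, a meromorphic function on the disc.
For fixed $j$, each Laurent coefficient of $\delta^{-j}f$ at a given point of
the disc is a bounded linear form in $f\in\cB$. It follows that each Laurent
coefficient of \eqref{disc} is a sequence in $\cS(\C_\ell\{M\})$, whose value
at zero is the corresponding Laurent coefficient of $E$. At $q=\xi'$ the
expansion of $E$ is therefore $E_{\xi'}(w)$, by Lemma~\ref{indep}. At $q=\xi$
the sequences in question arise from the Laurent coefficients of
$z_{nM}(w;q)$ by the substitution $M\mapsto\ell M$. So by Theorem~\ref{mult}
the expansion of $E$ there is $\phi_\ell^*E_\xi(w)$.

By the identity theorem, a linear form on $\C_\ell\otimes\h$ annihilates $E$
if and only if it annihilates all its Laurent coefficients at any one point.
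Hence the two expansions have the same span.
\end{proof}

\section{The cyclotomic Kaneko--Zagier correspondence}\label{secmain}

Theorem~\ref{glue} leads from $V_1$ to $V_{\ell\ell'}$ in two ways, by
applying $\phi_\ell$ and $\phi_{\ell'}$ in either order. This will force
$V_1$ to be stable under commutators.

Let $G_k=U_k\rtimes\mathbb G_m$ be the quotient of $G$ obtained by killing
the part of the Lie algebra of $U$ of weight greater than $k$. Let
$\mathcal P\subset G_k(\C)$ be the semigroup generated by the elements
$\iota(\phi_\ell)$, for all odd primes $\ell$ and all field embeddings
$\iota\colon\Q_\ell\to\C$.

\begin{Lemma}\label{dense}
The semigroup $\mathcal P$ is Zariski dense in $G_k(\C)$.
\end{Lemma}

\begin{proof}
The closure $G'$ of $\mathcal P$ is a closed subsemigroup of an algebraic
group, hence a subgroup. It maps onto $\mathbb G_m$. So it suffices to show
that $U'=G'\cap U_k$ maps onto $U_k^{\mathrm{ab}}$. The image is a linear
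subspace stable under $\mathbb G_m$, and the weights of $U_k^{\mathrm{ab}}$
are distinct. If the image is proper, then $\za(j)$ vanishes on $U'$ for some
odd $j$ with $3\le j\le k$.

Let $u\,\tau(c)$ act on $\C$ by $x\mapsto c^jx+\za(j)(u)$. Since $U'$ acts
trivially, the $\iota(\phi_\ell)$ act by commuting affine maps. Each has a
unique fixed point, so they share a fixed point $x_0$. Thus
\begin{equation*}
\iota\big(\za(j)(u_\ell)\big)=(1-\ell^{-j})\,x_0
\qquad\text{for all $\ell$ and $\iota$.}
\end{equation*}
Composing $\iota$ with automorphisms of $\C$ shows that $x_0\in\Q$. By (M3),
$L_\ell(j,\omega^{1-j})=\pm(1-\ell^{-j})x_0$ for all odd $\ell$. On the other
hand, the formula in \cite[Thm.~5.11]{W} gives
\begin{align*}
\ell(j-1)L_\ell(j,\omega^{1-j})
&=\sum_{m=1}^{\ell-1}m^{1-j}\sum_{i\ge0}\binom{1-j}iB_i
\Big(\frac\ell m\Big)^i\\
&\equiv\sum_{m=1}^{\ell-1}m^{1-j}\pmod{\ell\Z_\ell}.
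\end{align*}
For $\ell>j$ the last sum is divisible by $\ell$. Then
$L_\ell(j,\omega^{1-j})\in\Z_\ell$, and so $x_0\in\ell\Z_\ell$. As this holds
for all large $\ell$, we get $x_0=0$. But for $\ell=3$ the sum is congruent
to $2$, so that $L_3(j,\omega^{1-j})\ne0$. This is a contradiction.
\end{proof}

\begin{Lemma}\label{one}
For every $w\in\h[q]$, the space $\za_\cS(V_1)\subset\Za$ is either zero or
contains $1$.
\end{Lemma}

\begin{proof}
Choose $k$ so that $V_1$ involves only indices of weight at most $k$. On such
indices $G$ acts through $G_k$. Put $V=\C\otimes V_1$. If $g\in\mathcal P$ is
a product of generators belonging to the primes $\ell_1,\dots,\ell_m$, then
Theorem~\ref{glue} gives $g^*V=\C\otimes V_{\ell_1\cdots\ell_m}$. Hence
\begin{equation*}
(gg')^*V=(g'g)^*V
\end{equation*}
for all $g,g'\in\mathcal P$. This is a closed condition, so by
Lemma~\ref{dense} it holds for all $g,g'\in G_k(\C)$. Thus $V$ is stable
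under the commutator subgroup of $G_k$. That subgroup is $U_k$, because
$\mathbb G_m$ acts on $U_k$ with nonzero weights.

By \eqref{equiv}, $\za_\cS(V_1)$ is now a finite-dimensional space of
functions on $U$ which is stable under left translation. If it is not zero,
it contains a nonzero invariant vector, since $U$ is prounipotent. An
invariant function is constant.
\end{proof}

We define the \emph{$q$-deformed motivic symmetric value} of $w\in\h[q]$ by
\begin{equation*}
S(w)=\za_\cS(E_1(w))\in\Za[[q-1]].
\end{equation*}
Its constant term is $\za_\cS(w|_{q=1})$, and its other coefficients can be
computed from \eqref{abel}. Since $\ev$ turns products of sequences into
harmonic products, (M2) gives $S(w*_qw')=S(w)S(w')$. Let $\nu_p$ be the
$(1-\xi_p)$-adic valuation of $\Q(\xi_p)$, so that $\nu_p(p)=p-1$.

\begin{Theorem}\label{main}
Let $w\in\h[q]$, and let $\chi\colon\Za\to K$ be any homomorphism to a nonzero
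$\Q$-algebra. The following statements are equivalent.
\begin{enumerate}
\item[(a)] $\zc(w)=0$, that is, $z_p(w;\xi_p)\equiv0\pmod p$ for all large
primes $p$.
\item[(b)] $\limsup_{p\to\infty}\nu_p(z_p(w;\xi_p))=\infty$.
\item[(c)] $\chi(S(w))=0$ in $K[[q-1]]$.
\item[(d)] $S(w)=0$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The coefficients of $S(w)$ span $\za_\cS(V_1)$, and $\chi(1)\neq0$. So (c) and
(d) are equivalent by Lemma~\ref{one}. Clearly (a) implies (b).

Let $p$ be such that $w$ is $p$-integral. Then
$z_p(w;q)\in\Z_{(p)}[[q-1]]$, and we may substitute $q=\xi_p$ in this series.
Put $e_j=\ev\sigma_j$, so that the $e_j$ span $V_1$. By Lemma~\ref{integ},
\begin{equation}\label{modp}
z_p(w;\xi_p)\equiv\sum_{j=0}^{p-2}H_p(e_j)\,(\xi_p-1)^j\pmod p.
\end{equation}
The powers of $\xi_p-1$ occurring here form a basis of $\Z[\xi_p]/(p)$ over
$\Z/(p)$.

Assume (b), and choose an infinite set of primes along which the valuation
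tends to infinity. By \eqref{modp}, each $v\in V_1$ satisfies
$H_p(v)\equiv0\pmod p$ for all large $p$ in this set. If (d) were false,
Lemma~\ref{one} would give a $v\in V_1$ with $\za_\cS(v)=1$. By (M2) we would
have $H_p(v)\equiv1\pmod p$ for all large $p$, a contradiction. Thus (b)
implies (d).

Finally, assume (d). Let $v_1,\dots,v_m$ be a basis of the lattice of vectors
in $V_1$ with integer coordinates. By (M2) there is a $p_0$ such that
$H_p(v_i)\equiv0\pmod p$ for all $i$ and all $p\ge p_0$. For $j\le p-2$ the
vector $e_j$ is $p$-integral, hence a $\Z_{(p)}$-linear combination of the
$v_i$. So for large $p$ every term in \eqref{modp} vanishes, which is (a).
\end{proof}

The last assertion of the following corollary is the conjecture of Bachmann,
Takeyama and Tasaka.

\begin{Corollary}\label{btt}
The assignment $\zc(w)\mapsto S(w)$ is a well-defined injective homomorphism
of $\Q$-algebras $\Zc\to\Za[[q-1]]$. There is a homomorphism $\Zc\to\Za$ with
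$\zc(\bk)\mapsto\za_\cS(\bk)$. In particular, there is a homomorphism of
$\Q$-algebras
\begin{equation*}
\Zc\longrightarrow\cZ/\zeta(2)\cZ,\qquad\zc(\bk)\longmapsto\zeta_\cS(\bk).
\end{equation*}
\end{Corollary}

\begin{proof}
The first assertion follows from the equivalence of (a) and (d), as both
$\zc$ and $S$ are multiplicative for $*_q$. For the others, take constant
terms and then apply the homomorphism in (M1).
\end{proof}

\section{Further consequences}\label{secmore}

\subsection{Rational power series}

In Theorem~\ref{main} we may take for $\chi$ the evaluation at the identity
of $U$. Then $\chi(S(w))$ is the coefficient of $\varnothing$ in $E_1(w)$,
whose definition involves neither primes nor motives.

\begin{Corollary}
Sending $\zc(w)$ to the coefficient of $\varnothing$ in $E_1(w)$ embeds $\Zc$
into $\Q[[q-1]]$. In particular, $\Zc$ is an integral domain.
\end{Corollary}

For instance, the expansion of $1/[m]$ in Bernoulli numbers gives
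\begin{equation*}
E_1((1))=\frac{q-1}{\log q}\,(1)+\frac{q-1}2\,\varnothing,
\end{equation*}
in agreement with $\zc(1)=(\boldsymbol\xi-1)/2$.

\begin{Remark}
The implication from (b) to (a) shows that a congruence
$z_p(w;\xi_p)\equiv0\pmod p$ which holds for infinitely many primes holds for
all but finitely many.
\end{Remark}

\subsection{Independence}

Since $\Za$ is known explicitly, we also obtain unconditional lower bounds.

\begin{Corollary}
The dimension of $\Zc_k$ is at least the coefficient of $x^k$ in
$(1+x)/(1-x^2-x^3)$. Moreover, $\Zc$ has infinite transcendence degree
over $\Q$.
\end{Corollary}

\begin{proof}
The map $\za_\cS\colon\h\to\Za$ is onto in each weight. This is Yasuda's
theorem \cite{Ya}, whose proof uses only the double shuffle relations (see
\cite{BR}). So $\Zc$ maps onto $\Za$, a polynomial ring in infinitely many
variables, and the second assertion follows.

For each $j\le k$ choose elements $w_{j,i}\in\h$ of weight $j$ whose images
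form a basis of the weight $j$ part of $\Za$. By \eqref{shift}, the elements
$(1-\boldsymbol\xi)^{k-j}\zc(w_{j,i})$ lie in $\Zc_k$. Their images in
$\Za[[q-1]]$ have lowest terms $(1-q)^{k-j}\za_\cS(w_{j,i})$, so they are
linearly independent. By (M1), the Poincar\'e series of $\Za$ is
$(1-x^2)/(1-x^2-x^3)$. Summing over $j\le k$ divides it by $1-x$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR} H.~Bachmann and Risan, \emph{Formal finite multiple zeta
values}, arXiv:2608.15480.

\bibitem{BTT} H.~Bachmann, Y.~Takeyama and K.~Tasaka, \emph{Cyclotomic
analogues of finite multiple zeta values}, Compos.\ Math.\ \textbf{154}
(2018), 2701--2721.

\bibitem{B} F.~Brown, \emph{Mixed Tate motives over $\Z$}, Ann.\ of Math.\
\textbf{175} (2012), 949--976.

\bibitem{Ch} A.~Chatzistamatiou, \emph{On integrality of $p$-adic iterated
integrals}, J.~Algebra \textbf{474} (2017), 240--270.

\bibitem{CU} A.~Chatzistamatiou and S.~\"Unver, \emph{On $p$-adic periods for
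mixed Tate motives over a number field}, Math.\ Res.\ Lett.\ \textbf{20}
(2013), 825--844.

\bibitem{Co} R.~F.~Coleman, \emph{Dilogarithms, regulators and $p$-adic
$L$-functions}, Invent.\ Math.\ \textbf{69} (1982), 171--208.

\bibitem{DG} P.~Deligne and A.~B.~Goncharov, \emph{Groupes fondamentaux
motiviques de Tate mixte}, Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ \textbf{38}
(2005), 1--56.

\bibitem{F} H.~Furusho, \emph{$p$-adic multiple zeta values II. Tannakian
interpretations}, Amer.\ J.\ Math.\ \textbf{129} (2007), 1105--1144.

\bibitem{GSWZ} S.~Garoufalidis, P.~Scholze, C.~Wheeler and D.~Zagier,
\emph{The Habiro ring of a number field}, arXiv:2412.04241.

\bibitem{H} K.~Habiro, \emph{Cyclotomic completions of polynomial rings},
Publ.\ Res.\ Inst.\ Math.\ Sci.\ \textbf{40} (2004), 1127--1146.

\bibitem{J1} D.~Jarossay, \emph{Pro-unipotent harmonic actions and a
computation of $p$-adic cyclotomic multiple zeta values}, arXiv:1501.04893.

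\bibitem{J2} D.~Jarossay, \emph{Adjoint cyclotomic multiple zeta values and
cyclotomic multiple harmonic values}, arXiv:1412.5099.

\bibitem{K} M.~Kaneko, \emph{An introduction to classical and finite multiple
zeta values}, Publ.\ Math.\ Besan\c con (2019), no.~1, 103--129.

\bibitem{O} T.~Ohtsuki, \emph{A polynomial invariant of integral homology
$3$-spheres}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{117} (1995),
83--112.

\bibitem{R} J.~Rosen, \emph{The completed finite period map and Galois theory
of supercongruences}, Int.\ Math.\ Res.\ Not.\ (2019), 7379--7405.

\bibitem{S} M.~Schlosser, \emph{Summation formulae for noncommutative
hypergeometric series}, arXiv:math/0411136.

\bibitem{Se} S.~Seki, \emph{On the refined Kaneko--Zagier conjecture},
arXiv:2611.24933.

\bibitem{TT} Y.~Takeyama and K.~Tasaka, \emph{Supercongruences of multiple
harmonic $q$-sums and generalized finite/symmetric multiple zeta values},
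Kyushu J.\ Math.\ \textbf{77} (2023), 75--120.

\bibitem{T} J.~A.~Tirao, \emph{The matrix-valued hypergeometric equation},
Proc.\ Natl.\ Acad.\ Sci.\ USA \textbf{100} (2003), 8138--8141.

\bibitem{Ts} H.-C.~Tsui, \emph{Multiple zeta values in positive
characteristic: a Kaneko--Zagier-type conjecture}, arXiv:2609.37450.

\bibitem{U} S.~\"Unver, \emph{$p$-adic multi-zeta values}, J.~Number Theory
\textbf{108} (2004), 111--156.

\bibitem{W} L.~C.~Washington, \emph{Introduction to Cyclotomic Fields}, 2nd
ed., Springer, New York, 1997.

\bibitem{Y} G.~Yamashita, \emph{Bounds for the dimensions of $p$-adic
multiple $L$-value spaces}, Doc.\ Math., Extra Vol.\ Suslin (2010), 687--723.

\bibitem{Ya} S.~Yasuda, \emph{Finite real multiple zeta values generate the
whole space $Z$}, Int.\ J.\ Number Theory \textbf{12} (2016), 787--812.

\end{thebibliography}

\end{document}
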